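\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\bR{\mathbb{R}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cK{\mathcal{K}}
\def\cV{\mathcal{V}}
\def\cT{\mathcal{T}}
\def\cA{\mathcal{A}}
\def\eps{\varepsilon}
\DeclareMathOperator{\diag}{diag}
\numberwithin{equation}{section}

\begin{document}

\title[Lower bounds for symbols of variable sign]{The Fefferman--Phong lower bound for symbols of variable sign and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
According to a conjecture of Fefferman and Phong, a pseudodifferential operator should be essentially nonnegative when its symbol is nonnegative on average over the canonical images of a Planck cell. Lerner and Nourrigat obtained such results for magnetic Schr\"odinger operators and in dimension one. We prove this lower bound in every dimension, under the weaker assumption that no such image lies in the region where the symbol is negative.

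In particular, the Weyl quantization of a real symbol of order $m<2$ is bounded below if the Gromov width of that region does not exceed a constant depending only on $m$ and the dimension. The proof combines an operator-valued version of Fefferman's Main Lemma with Bernstein inequalities on spectral subspaces.
\end{abstract}
\maketitle

\section{Introduction and discussion of the main results}
We study an old question about pseudodifferential operators: how large can the region where the symbol is negative be, if the operator is to remain essentially nonnegative? We obtain a criterion which involves {\it only the symplectic size of that region}.

\subsection{Lower bounds in terms of testing boxes}
Let $C_b^\infty(\bR^{2n})$ be the space of {\it real} smooth functions that are bounded with all their derivatives. For $h\in(0,1]$ consider the Weyl quantization
\[
a^wu(x)=(2\pi h)^{-n}\iint e^{\frac ih(x-x')\xi}\,a\Big(\frac{x+x'}2,\xi\Big)u(x')\,dx'\,d\xi .
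\]
The Fefferman--Phong inequality \cite{FP78} states that, uniformly on bounded subsets of $C_b^\infty(\bR^{2n})$,
\begin{equation}\label{FP}
a\geq0\quad\Longrightarrow\quad a^w\geq-Ch^2 .
\end{equation}
The sign condition is not necessary. For instance $x^2+\xi^2-h$ is negative on a disc of area $\pi h$, but its quantization is nonnegative, because the disc is too small to carry a quantum state. Fefferman and Phong \cite{FP81} (see also \cite{F,LN}) conjectured that this is the general mechanism, so that lower bounds should be read off the behavior of the symbol on canonical images of a cube of Planck size. We will use the following family of images. Let $Q=[0,1]^{2n}$.

\begin{definition}[Testing boxes]\label{def box}
Let $\delta\in(0,1/2]$ and let $K\geq1$ be an integer. A $(\delta,K)$-box is a set $B=\Phi(Q)$, where $\Phi:Q\to\bR^{2n}$ is a smooth embedding such that
\[
\Phi^*\Big(\sum_j d\xi_j\wedge dx_j\Big)=h\sum_j\delta_j\,d\xi_j\wedge dx_j,\qquad |\partial^\alpha\Phi|\leq h^{\delta|\alpha|}\quad(1\leq|\alpha|\leq K),
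\]
for some constants $\delta_j\in[\delta,1]$. We write $[a]_B=\int_Qa\circ\Phi$ for the mean of $a$ on $B$.
\end{definition}

Euclidean cubes of side $h^{1/2}$ are boxes, but a box may also be long, thin and curved. Let
\[
\boldsymbol\lambda_{\delta,K}(a,h):=\inf\big\{\max_Ba:\ B\text{ is a }(\delta,K)\text{-box}\big\},
\]
and denote by $\sigma(a^w)$ the spectrum of $a^w$ in $L^2(\bR^n)$.

\begin{theorem}\label{main}
For every $n\geq1$ and $\eps>0$ there exists $\delta=\delta(n,\eps)>0$ with the following property. For every bounded set $\cF\subset C_b^\infty(\bR^{2n})$ and every $K$ there is $C>0$ such that
\begin{equation}\label{eq main}
\inf\sigma(a^w)\geq\boldsymbol\lambda_{\delta,K}(a,h)-Ch^{2-\eps},\qquad a\in\cF,\ h\in(0,1].
\end{equation}
\end{theorem}

Thus $a^w\geq-Ch^{2-\eps}$ if no box is contained in $\{a<0\}$, and a fortiori if all the means $[a]_B$ are nonnegative. Nothing is assumed about the zero set of $a$ or the size of its negative part.

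The starting point of the proof is the method used by Nicola \cite{N} for anti-Wick operators. There, the Poincar\'e inequality and the Muckenhoupt property of the weight give a version of the Main Lemma of \cite{F}. A Bernstein-type inequality, which comes from a reproducing formula, then allows one to replace the symbol by its averages at a sufficiently small scale. Smooth symbols are treated through their Taylor polynomials.

We apply this method to $h^2D_{x_1}^2+V(x_1)$, where the $V(x_1)$ are pseudodifferential operators in the remaining variables, which do not commute and have no sign. The reproducing kernel space is replaced by the spectral subspaces of the operator itself. No reproducing formula is available, and most of the work goes into the Bernstein inequality, which we prove by induction on $n$ together with the lower bound. The reduction to this model by a Calder\'on--Zygmund decomposition and canonical transformations, and the use of averaged potentials to lower the dimension, are due to Fefferman and Phong \cite{FP78,FP82,F}.

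\subsection{Applications to G\aa rding inequalities}
Let $S^m$ be the class of symbols with $|\partial_x^\alpha\partial_\xi^\beta a|\leq C_{\alpha\beta}(1+|\xi|)^{m-|\beta|}$. The {\it Gromov width} of an open set $\Omega\subset\bR^{2n}$ is the supremum of the numbers $\pi r^2$ such that a ball of radius $r$ embeds symplectically in $\Omega$.

\begin{corollary}\label{cor gromov}
For every $n\geq1$ and $\eps>0$ there exists $c=c(n,\eps)>0$ such that, if $a\in S^m$ is real and $\{a<0\}$ has Gromov width at most $c$, then
\[
\langle a^w(x,D)u,u\rangle\geq-C\|u\|^2_{H^{(m-2+\eps)/2}},\qquad u\in\mathcal S(\bR^n),
\]
for some $C>0$. In particular, if $m=2-\eps$ then $a^w(x,D)$ is bounded below in $L^2(\bR^n)$.
\end{corollary}

\begin{remark}\
\begin{itemize}
\item[(a)] The hypothesis holds if $a$ has nonnegative mean on every canonical image of the ball with $\pi r^2=c$. By the nonsqueezing theorem \cite{G}, it also holds if $\{a<0\}$ embeds symplectically in the cylinder $\{\pi(x_1^2+\xi_1^2)<c\}$. No estimate on this embedding is required.
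\item[(b)] The size of the boxes is optimal up to the value of $\delta$. Let $n=1$ and, here and in the sequel,
\[
\omega(s):=s^2/(1+s^2).
\]
The symbol $\omega(x)+\omega(\xi)-2h$ is negative on a set of area $2\pi h(1+o(1))$, and testing on a Gaussian gives $\inf\sigma(a^w)\leq-h$.
\item[(c)] Theorem \ref{main} is false for $\eps=0$, whatever $\delta$ is. Take $h=e^{-k}$ and $a_k=\omega(\xi)-h^2k\sin^2(kx)$, a bounded sequence in $C_b^\infty(\bR^2)$. The components of $\{a_k<0\}$ have area $O(hk^{-1/2})$, so $\boldsymbol\lambda_{\delta,K}(a_k,h)\geq0$ for large $k$. However, $h^{-2}\langle a_k^wu,u\rangle\to-\infty$ for each nonzero $u\in C_c^\infty(\bR)$.
\end{itemize}
\end{remark}

\subsection{Relation to earlier work}
The inequalities of Melin \cite{Me} and H\"ormander \cite{H77} allow negative values of the symbol which are compensated by the positive trace of its Hessian; see also \cite{FP81}. For {\it nonnegative} symbols, Fefferman and Phong \cite{FP82,F} determined the bottom of the spectrum in terms of testing boxes, up to a multiplicative constant. Because of that constant, one cannot pass to symbols of variable sign by adding a number to $a$.

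The closest work is that of Lerner and Nourrigat \cite{LN}. They derived G\aa rding inequalities from the nonnegativity of averages on canonical images of a ball, for magnetic Schr\"odinger operators and for pseudodifferential operators in dimension one. To the best of our knowledge, the case of general symbols in dimension $n\geq2$ was open.

Our induction uses an auxiliary a priori estimate (Corollary \ref{cor apriori}). Estimates of that kind were proposed in \cite{F} and studied by H\'erau \cite{He}, Maniccia and Mughetti \cite{MM1,MM2} and Mustapha \cite{Mu}. We need a version for symbols which are nonnegative only in mean, and we prove it below.

\subsection{Further developments}
Theorem \ref{main} is a lower bound only. We do not prove that a large curved box inside $\{a<0\}$ forces negative spectrum, and we do not know whether a large Gromov width is enough for that. It would also be interesting to count the negative eigenvalues in terms of disjoint boxes, and to have an explicit value of $\delta$.

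\section{Preliminary results}
\subsection{Weyl calculus}\label{sec weyl}
We use the composition theorem, the $L^2$ boundedness theorem and the sharp G\aa rding inequality in the classes $S(m,g)$ \cite[Theorems 18.5.4, 18.6.3, 18.6.7]{H}. The first two are also used for symbols whose values are operators between Hilbert spaces. The bounds depend only on seminorms of the symbols and on the structure constants of the metric and weights; see also \cite{D}.

We need Egorov's theorem in the following form. Let $\kappa$ be the composition of a fixed linear symplectic map with the time-one flow of a real Hamiltonian $q_s$, which ranges in a bounded subset of $C_c^\infty([0,1]\times\bR^{2n})$. There is a unitary operator $U$ such that
\begin{equation}\label{egorov}
U^*b^wU=(b\circ\kappa+h^2e)^w,
\end{equation}
where $e$ stays in a bounded subset of $C_b^\infty$ when $b$ does. With $h$ in place of $h^2$, this is \cite[Theorem 11.1]{Z} combined with metaplectic covariance. The extra factor $h$ follows by applying that result to the remainder in Duhamel's formula, since the Weyl symbol of $\frac ih[q_s^w,b^w]$ differs from the Poisson bracket by $O(h^2)$ in $C_b^\infty$.

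We will also use the following {\it absorption property}: if $\cF_1,\cF_2,\dots$ are bounded in $C_b^\infty$, then so is $\bigcup_jc_j\cF_j$ for suitable $c_j>0$. Indeed, it suffices that the $C^j$ norm be at most $1$ on $c_j\cF_j$.

High energies are covered by the symbolic calculus.

\begin{lemma}\label{lem easy}
Let $\cF\subset C_b^\infty(\bR^{2n})$ be bounded and fix $K$. For $a\in\cF$ with $a\geq-h^{1/3}$ and $\lambda\geq h^{1/10}$ there is an operator $S$ such that, uniformly as $h\to0$,
\[
a^w\geq-o(\lambda^2),\qquad\|u-Su\|^2\leq2\lambda^{-2}\langle a^wu,u\rangle+o(1)\|u\|^2 .
\]
Moreover $\|b_1^w\cdots b_k^wS\|\leq(1+o(1))\lambda^{d_1+\dots+d_k}$ whenever $0\leq k\leq K$, $b_i\in\cF$, $d_i\in\{0,1,2\}$ and $|b_i|\leq\lambda^{d_i}$ on $\{|a|\leq\lambda^2\}$.
\end{lemma}
\begin{proof}
The first bound follows from \eqref{FP}. Let $\phi\in C_c^\infty(-1,1)$, with $0\leq\phi\leq1$ and $\phi=1$ on $[-\frac12,\frac12]$. Set $s=\phi(a/\lambda^2)$ and $S=s^w$. Then $s$ is bounded in the class $S_{1/5}$ of symbols with $\partial^\alpha s=O(h^{-|\alpha|/5})$. The symbol $2a/\lambda^2-(1-s)^2$ lies in $h^{-1/5}S_{1/5}$ and is at least $-2h^{2/15}$. Hence the sharp G\aa rding inequality gives the second bound.

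Now expand the symbol of $\lambda^{-d_1}b_1^w\cdots\lambda^{-d_k}b_k^wS$. On the support of $s$ each factor is bounded by $1$, and each derivative costs $O(h^{-1/5})$. So the term of order $l$ lies in $h^{3l/5}S_{1/5}$, while the remainder of order $l$ lies in $h^{(3l-k)/5}S_{1/5}$. The leading term is bounded by $1$, so its quantization has norm at most $1+o(1)$.
\end{proof}

\subsection{Local means}
The next lemma takes the place of the Muckenhoupt property of polynomials.

\begin{lemma}\label{lem means}
Let $F\in C^N([0,2]^l)$ have derivatives of order $N$ bounded by $M$. Let $R=\prod_i[0,s_i]$, with $0<s_i\leq1$, and let $G(z)$ be the mean of $F$ on $z+R$. Then
\[
\|F\|_{C^N([0,2]^l)}\leq C_{l,N}\Big(M+\int_{[0,1]^l}|G|\Big).
\]
\end{lemma}
\begin{proof}
By Taylor's formula we may assume that $F$ is a polynomial of degree less than $N$. On such polynomials the map $F\mapsto G$ is the identity plus a uniformly bounded operator which lowers the degree, so its inverse is uniformly bounded. We conclude by the equivalence of norms in finite dimension.
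\end{proof}

\subsection{A Bernstein inequality on spectral subspaces}
For a bounded operator $A\geq0$ we set $P_E=\mathbf 1_{[0,E]}(A)$. The following lemma transfers estimates from a family of approximating operators to $P_E$. It is a quantitative variant of the theory of quasi-analytic and Stieltjes vectors \cite{Nu,MMc}. We agree that $0^0=1$.

\begin{lemma}\label{lem bern}
There are numbers $\eta_q>0$, decreasing in $q\geq1$, with the following property. Given $q$ and $C_0\geq1$, there exist $K_0$ and $C_1$ such that the following holds. Let $A\geq0$ and $T$ be bounded operators on a Hilbert space and let $E_0,M>0$. Suppose that for every $E\geq E_0$ there is an operator $S_E$ with
\begin{gather*}
\|u-S_Eu\|^2\leq C_0E^{-1}\langle Au,u\rangle+\eta_q\|u\|^2,\\
\|A^kS_E\|\leq C_0^{k+1}(k^2E)^k,\qquad\|TA^kS_E\|\leq ME^{k+q}\qquad(0\leq k\leq K_0).
\end{gather*}
Then $\|TP_E\|\leq C_1ME^q$ for every $E\geq E_0$.
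\end{lemma}
\begin{proof}
Set $c_q=1+2^{q+1}$, $\varrho=(2c_q(1+3^{q+1}))^{-1}$, $\eta_q=\varrho^2/2$, $L=C_0/\eta_q$ and $M_k=C_0^{k+1}(k^2L)^k$. Let $\phi:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

The series $\sum_{k\geq0}2^{-k}M_k^{-2}s^{2k}$ is at least $ce^{c\sqrt s}$ for some $c>0$, as one sees from a term with $k$ close to a small multiple of $\sqrt s$. By Bernstein's weighted approximation theorem \cite[Chapter VI]{Ko}, for any $c'>0$ each function in $C_c(\bR)$ is a limit of polynomials in the norm $\sup_x|f(x)|e^{-c'|x|}$. We apply this to $\phi(x^2)$ and take even parts. We obtain a polynomial $\pi$ such that
\begin{equation}\label{approx}
(1+s)^{2q+2}|\phi(s)-\pi(s)|^2\leq\frac{\varrho^2}2\sum_{k=0}^{K_0}2^{-k}M_k^{-2}s^{2k},\qquad s\geq0,
\end{equation}
for some $K_0\geq\deg\pi$. Indeed, we first get this inequality with $\varrho^2/4$ and the full series. The series can then be truncated, because it converges locally uniformly and one of its terms dominates the left-hand side at infinity.

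Let $\Theta=\sup_{E\geq E_0}E^{-q}\|TP_E\|$, which is finite. Splitting a vector $w$ according to the spectral intervals $[0,E]$ and $(2^{j-1}E,2^jE]$, $j\geq1$, gives
\[
\|Tw\|\leq c_q\Theta E^q\|(1+A/E)^{q+1}w\|,\qquad E\geq E_0 .
\]
Let $u=P_Eu$ be a unit vector and let $v=S_{LE}u$. Then $\|u-v\|\leq\varrho$ and $\|(A/E)^kv\|\leq M_k$ for $k\leq K_0$. Consider
\[
w=u-\pi(A/E)v=\phi(A/E)(u-v)+(\phi-\pi)(A/E)v .
\]
By \eqref{approx}, $\|(1+A/E)^{q+1}w\|\leq(3^{q+1}+1)\varrho$. Therefore
\[
\|Tu\|\leq\|T\pi(A/E)v\|+\tfrac12\Theta E^q\leq(CM+\tfrac12\Theta)E^q,
\]
where $C$ depends only on $\pi,L,q$. Hence $\Theta\leq2CM$.
\end{proof}

\subsection{The Main Lemma for operator-valued potentials}
Let $\cK$ be a Hilbert space. For $u\in L^2(\bR;\cK)$ and $j\in\mathbb Z$ set $u_j=\int_j^{j+1}u$. Since $(1+D_t^2)^{-1}$ has kernel $\frac12e^{-|t-s|}$, Jensen's inequality yields the Poincar\'e inequality
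\begin{equation}\label{poincare}
\begin{aligned}
\sum_j\int e^{-|t-j|}\|u(t)-u_j\|^2dt&\leq e\iint e^{-|t-s|}\|u(t)-u(s)\|^2\,ds\,dt\\
&=4e\,\langle D_t^2(1+D_t^2)^{-1}u,u\rangle .
\end{aligned}
\end{equation}
Let $\vartheta=\mathbf 1_{[0,1]}*\mathbf 1_{[0,1]}$. The following result should be compared with the Main Lemma of \cite{F} and with \cite[Lemma 3.1]{N}. Notice that the potential need not be nonnegative.

\begin{lemma}\label{lem main}
Let $\cV(t)$ be a bounded continuous family of self-adjoint operators on $\cK$, and set $\cV_j=\int\vartheta(t-j)\cV(t)\,dt$. Assume that
\begin{equation}\label{dom}
\|\cV(t)v\|\leq C_0(\|\cV_jv\|+\|v\|),\qquad t\in[j,j+2],\ j\in\mathbb Z.
\end{equation}
Let $\cT$ be a bounded operator on $L^2(\bR;\cK)$ such that $\frac12D_t^2(1+D_t^2)^{-1}\leq\cT\leq1+D_t^2$ and $\cV+\cT\geq0$. Then, with $\cA=\cV+2\cT$,
\[
\sum_j\|\mathbf 1_{[1,\infty)}(\cV_j)u_j\|^2\leq C\langle\cA u,u\rangle,
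\]
where $C$ depends only on $C_0$.
\end{lemma}
\begin{proof}
Set $g_j=\mathbf 1_{[1,\infty)}(\cV_j)u_j$ and $G^2=\sum\|g_j\|^2$. Let $w_j=\cV_j^{-1}g_j$, the inverse being taken on the range of this projection, and $w=\sum\vartheta(\cdot-j)w_j$. By \eqref{dom}, $\|\cV(t)w_j\|\leq2C_0\|g_j\|$ on $[j,j+2]$. Thus $\|w\|+\|w'\|+\|\cV w\|\leq CG$, and $\langle\cA w,w\rangle\leq CG^2$. Now
\[
G^2=\sum_j\langle u_j,\cV_jw_j\rangle=\langle u,(\cA-2\cT)w\rangle-\sum_j\int\vartheta(t-j)\langle u(t)-u_j,\cV(t)w_j\rangle\,dt .
\]
Since $0\leq\cT\leq\cA$, the Cauchy--Schwarz inequality and \eqref{poincare} bound both terms by $CG\langle\cA u,u\rangle^{1/2}$.
\end{proof}

\section{Proof of Theorem \ref{main}}
\subsection{The inductive statement}
Given $h,\delta,K$, we say that $a$ is {\it nonnegative in mean} if $[a]_B\geq0$ for every $(\delta,K)$-box $B$. In that case we say that $b$ has {\it degree} $d\in\{0,1,2\}$ with respect to $(a,\lambda)$ if
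\[
|[b]_B|\leq([a]_B+\lambda^2)^{d/2}\qquad\text{for every $(\delta,K)$-box }B.
\]

\begin{proposition}\label{pro ind}
Let $n\geq0$, let $\cF\subset C_b^\infty(\bR^{2n})$ be bounded, and let $\eps,\eta\in(0,1/5]$. There exist $\delta\in(0,1/2]$, $\gamma\in[0,1)$ and $C\geq1$ such that the following holds for every $K$ and all $h\leq h_0(\cF,\eps,\eta,K)$. If $a\in\cF$ is nonnegative in mean and $\lambda\geq h^{1-\eps}$, there is an operator $S$ on $L^2(\bR^n)$ such that
\begin{equation}\label{J}
\|u-Su\|^2\leq C\lambda^{-2}\langle a^wu,u\rangle+\eta\|u\|^2,
\end{equation}
and
\begin{equation}\label{B}
\|b_1^w\cdots b_k^wS\|\leq C^{k+1}(k^\gamma\lambda)^{d_1+\dots+d_k}
\end{equation}
whenever $0\leq k\leq K$ and $b_i\in\cF$ has degree $d_i$ with respect to $(a,\lambda)$. In particular,
\begin{equation}\label{P}
a^w\geq-\eta h^{2-2\eps}.
\end{equation}
\end{proposition}

For $n=0$ the symbols are numbers and the only box is a point. We can then take $S=1$ if $a\leq\lambda^2$, and $S=0$ otherwise. The inductive step occupies Sections \ref{sec model} and \ref{sec cz}. The statement becomes stronger as $K$ increases, so we may always assume that $K$ is large.

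\begin{corollary}\label{cor apriori}
Assume that Proposition \ref{pro ind} holds in dimension $n$, and take $\eta\leq\eta_2$ there. For $K$ large, $h$ small, $a,\lambda$ as in that statement, and $b\in\cF$ of degree $2$ with respect to $(a,\lambda)$, we have
\[
\|b^wu\|\leq C\|(a^w+\lambda^2)u\|,
\]
with $C$ independent of $K$.
\end{corollary}
\begin{proof}
Let $E_0=\lambda^2$ and $A=a^w+E_0\geq E_0/2$. Both $a$ and $b$ have degree $2$ with respect to $(a,\sqrt E)$ when $E\geq E_0$. Expanding $A^k$ by the binomial formula, we can therefore apply Lemma \ref{lem bern}, and we get $\|b^wP_E\|\leq CE$ and $\|Ab^wP_E\|\leq CE^2$.

Let $\Delta_i$, $i\geq0$, be the spectral projection of $A$ on $[2^{i-1}E_0,2^iE_0)$. Using the adjoint of the first estimate if $i\leq j$, and the second estimate if $i>j$, we find $\|\Delta_ib^wA^{-1}\Delta_j\|\leq C2^{-|i-j|}$. Schur's test concludes the proof.
\end{proof}

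\subsection{Deduction of the main results}
\begin{proof}[Proof of Theorem \ref{main}]
We may assume $\eps\leq1/5$, $K$ large and, by $L^2$ boundedness, $h$ small. We first allow $\delta$ to depend on $\cF$. Subtracting from $a$ a constant of modulus at most $\|a\|_\infty$, and enlarging $\cF$ accordingly, we reduce to the case $\boldsymbol\lambda_{\delta,K}(a,h)=0$.

Let $\delta_0$ be given by Proposition \ref{pro ind} for $\cF+[0,1]$, $\eps/2$ and $\eta=1/5$. Let $N=\lceil3/\delta_0\rceil\leq K$. Suppose that $[a]_B<-h^2$ for some $(\delta_0,K)$-box $B=\Phi(Q)$. By the chain rule and Taylor's formula, $a\circ\Phi=P+O(h^3)$ on $Q$, where $P$ is a polynomial of degree less than $N$. Since $\int_QP<-h^2/2$, we have $\sup_Q|P|\geq h^2/2$ and
\[
-\min_QP\geq\frac12\int_Q|P|\geq c\sup_Q|P| .
\]
Also $|\nabla P|\leq c^{-1}\sup_Q|P|$ on $Q$, for a suitable $c=c(n,N)>0$. Hence $a\circ\Phi<0$ on a subcube of side $c'=c'(n,N)>0$. Its image is a $(c'^2\delta_0,K)$-box, which is impossible if we choose $\delta=c'^2\delta_0$. Thus $a+h^2$ is nonnegative in mean for the $(\delta_0,K)$-boxes, and \eqref{P} gives \eqref{eq main}.

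It remains to remove the dependence of $\delta$ on $\cF$. If $\delta$ works for $\cF$, so does every smaller number, and it also works for every subset of a positive multiple of $\cF$. If no $\delta$ worked for all bounded sets, we could choose for each $j\geq2$ a bounded set $\cF_j$ for which $1/j$ fails. Then no $\delta$ would work for a bounded set of the form $\bigcup_jc_j\cF_j$, contrary to what we have proved.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor gromov}]
Take a dyadic partition $\sum_{j\geq0}\phi_j(\xi)^2=1$, and dyadic cutoffs $\psi_j(\xi)\geq0$ equal to $1$ near the support of $\phi_j$. The first order terms cancel in the Weyl calculus, so that
\[
a^w(x,D)=\sum_j\phi_j(D)(\psi_ja)^w(x,D)\phi_j(D)
\]
modulo an operator of order $m-2$. With $h=2^{-j}$, the symbols $a_j=h^m(\psi_ja)(x,\xi/h)$ form a bounded set in $C_b^\infty$, and $\{a_j<0\}$ has Gromov width at most $ch$. Every box contains a symplectic image of a ball of radius $\frac12\sqrt{\delta h}$. So for $c=\delta/2$ we have $\boldsymbol\lambda_{\delta,1}(a_j,h)\geq0$. Theorem \ref{main} gives $(\psi_ja)^w(x,D)\geq-C2^{j(m-2+\eps)}$, and we sum over $j$.
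\end{proof}

\section{Schr\"odinger operators with a pseudodifferential potential}\label{sec model}
From now on $n\geq1$, and we assume Proposition \ref{pro ind} in dimension $n-1$. Points of $\bR^{2n}$ are written $(x_1,\xi_1,y)$, with $y\in\bR^{2n-2}$, and $\omega$ stands for $\omega(\xi_1)$.

Constants denoted by $C$ may depend on $n,\cF,\eps,\eta$, but {\it not on $h,\lambda,\delta,k,K$}. The smallness required of $h$, and the terms $o(1)$, $O_K(\cdot)$ and $O(h^\infty)$, may also depend on $\delta$ and $K$. They are uniform with respect to $\lambda$ and the symbols.

\begin{proposition}\label{pro model}
Given $\cF,\eps,\eta$ as in Proposition \ref{pro ind}, there exist $\delta\in(0,1/2]$, $\gamma\in[0,1)$ and $C\geq1$ such that the following holds for every $K$ and $h$ small. Let $V=V(x_1,y)\in\cF$, with $V\geq-h^{1/3}$, and assume that $2\xi_1^2+V$ is nonnegative in mean. Then
\[
(\omega+V)^w\geq-h^{2-\eps}.
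\]
Moreover, for $h^{1-\eps}\leq\lambda\leq h^{1/10}$ there is an operator $S$ which satisfies \eqref{J} with $a=\omega+V$, and \eqref{B} for $k\leq K$ and all $b_i\in\cF$ of degree $d_i$ with respect to $(2\xi_1^2+V,\lambda)$.
\end{proposition}

The rest of this section contains the proof.

\subsection{The averaged potentials}
Let $N=\lceil6/\eps\rceil$. We may assume $\eta\leq\eta_N$. Let $\cF_1$ be the set of the symbols $\omega+b$ and $s\,\partial_{x_1}^pb$, with $b\in\cF$, $0\leq s\leq1$ and $0\leq p<N$. By the absorption property there is a closed, convex, symmetric and bounded set $\cF'\subset C_b^\infty(\bR^{2n-2})$ which contains:
\begin{itemize}
\item the symbols $b(x_1,0,\cdot)+c$, for $b\in\cF$, $x_1\in\bR$ and $0\leq c\leq1$;
\item for each $p,q\geq0$, a positive multiple of $\{\partial_{x_1}^p\partial_{\xi_1}^qb(x_1,0,\cdot):b\in\cF_1,\ x_1\in\bR\}$.
\end{itemize}
Let $\delta',\gamma',C'$ be given by the inductive hypothesis for $\cF'$, $\eps/4$ and $\eta'=\eta/12$. By $B'$ we always denote a $(\delta',K)$-box in $\bR^{2n-2}$. We require $\delta\leq\min\{\delta',\eps/2\}$; one more condition on $\delta$ will appear in Section \ref{sec pos}.

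If $I\times J$ is a rectangle in the $(x_1,\xi_1)$ plane, with sides at most $h^{\eps/2}$ and area in $[\delta h,h]$, then $I\times J\times B'$ is a $(\delta,K)$-box. Choosing $J$ with an endpoint at $0$ we obtain
\begin{equation}\label{hyp}
\frac1{|I|}\int_I[V(x_1,\cdot)]_{B'}\,dx_1\geq-|J|^2 .
\end{equation}

Since no lower bound is known yet, we shift the operator. Set
\[
E_0=\max\big\{h^{2-\eps},\,-\inf\sigma(\tfrac12\omega^w+V^w)\big\},\quad T=\tfrac12\omega^w+E_0,\quad A=V^w+2T .
\]
Then $A\geq T\geq E_0$. We will eventually show that $E_0=h^{2-\eps}$.

Let $\sqrt{E_0}\leq\lambda\leq h^{1/10}$ and $r=h/\lambda$. Then $r,\lambda\leq h^{\eps/2}$ and $r^N\leq h^3$. For $j\in\mathbb Z$ define
\[
W_j(y)=\int\vartheta(t-j)V(rt,y)\,dt+\lambda^2,\qquad m_j=m_j(B')=([W_j]_{B'}+\lambda^2)^{1/2}.
\]
The function $\vartheta$ is an average of characteristic functions of unit intervals. Hence $W_j\in\cF'$ is nonnegative in mean, by \eqref{hyp} with $|I|=r$ and $|J|=\lambda$. In particular $\lambda\leq m_j\leq C$.

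Apply Lemma \ref{lem means} to $F(t)=[V(r(j+t),\cdot)]_{B'}$ and $R=[0,1]$. Here $G\geq-\lambda^2$, so that $\int_0^1|G|\leq\int_0^1G+2\lambda^2=m_j^2$. We get
\begin{equation}\label{Vder}
\big|[r^p\partial_{x_1}^pV(rt,\cdot)]_{B'}\big|\leq Cm_j^2,\qquad t\in[j,j+2],\ 0\leq p\leq N .
\end{equation}

\subsection{The approximating operator}
By the change of variable $x_1=rt$ we identify $L^2(\bR^n)$ with $L^2(\bR;\cK)$, where $\cK=L^2(\bR^{n-1})$. Then $hD_{x_1}=\lambda D_t$. Set $\cV(t)=\lambda^{-2}V(rt,\cdot)^w$ and $\cT=\lambda^{-2}T$, so that $\cV_j+1=\lambda^{-2}W_j^w$. Condition \eqref{dom} follows from \eqref{Vder} with $p=0$ and Corollary \ref{cor apriori} in dimension $n-1$. The other assumptions of Lemma \ref{lem main} hold by the definition of $E_0$ and because $E_0\leq\lambda^2\leq1$.

Fix an integer $M$ so large that
\begin{equation}\label{gamma}
\gamma'+\frac N{2M}\leq\gamma:=1-\frac1{2M},
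\end{equation}
and let $\theta(t)=c\int_0^1e^{-(t-s)^{2M}}ds$, with $c$ such that $\int\theta=1$. Then $\sum_j\theta(t-j)=1$. Let $L=(2C'/\eta')^{1/2}$, and let $S_j$ be the operator associated with $(W_j,L\lambda)$ by the inductive hypothesis. We define
\[
Su(t)=\sum_j\theta(t-j)S_ju_j .
\]

Write $u_j=g_j+v_j$, with $g_j=\mathbf 1_{[1,\infty)}(\cV_j)u_j$. Since $\langle W_j^wv_j,v_j\rangle\leq2\lambda^2\|v_j\|^2$, we have $\|v_j-S_jv_j\|^2\leq2\eta'\|u_j\|^2$. Also $\|S_j\|\leq C'$. By Jensen's inequality,
\[
\|u-Su\|^2\leq3\sum_j\Big(\int\theta(t-j)\|u(t)-u_j\|^2dt+C\|g_j\|^2+2\eta'\|u_j\|^2\Big).
\]
Thus \eqref{poincare} and Lemma \ref{lem main} give
\begin{equation}\label{JA}
\|u-Su\|^2\leq C\lambda^{-2}\langle Au,u\rangle+\tfrac12\eta\|u\|^2 .
\end{equation}

\subsection{Estimates for products}\label{sec words}
We prove \eqref{B} for all $b_i\in\cF_1$ which satisfy, with $d=d_i$,
\begin{equation}\label{deg}
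|[b]_{R\times B'}|\leq Cm_j^d
\end{equation}
for all $j$, all $B'$, and all $r\times\lambda$ rectangles $R\subset[jr,(j+2)r]\times[0,2m_j]$. By \eqref{Vder}, this covers the symbols in Proposition \ref{pro model}. It also covers, with $d=2$, the symbols $\omega+V$ and $r^p\partial_{x_1}^pV$, $p<N$.

Let $D=d_1+\dots+d_k$. By the Cauchy--Schwarz inequality it is enough to show, for $1\leq k\leq K$, that
\begin{equation}\label{word}
\big\|\lambda^{-D}b_1^w\cdots b_k^w\big(\theta(\cdot-j)S_jv\big)(t)\big\|_\cK\leq\frac{C^{k+1}k^{\gamma D}}{1+|t-j|^2}\|v\|_\cK .
\end{equation}
To simplify the notation we take $j=0$.

\smallskip
{\it Taylor expansion.} The operator $\lambda^{-d}b^w$ is the Weyl quantization of $\lambda^{-d}b(rt,\lambda\tau,y)$, with Planck constant $1$ in $(t,\tau)$ and $h$ in $y$. We replace it by
\[
\sum_{p+q<N_1}(t^p\tau^q)^w\otimes\lambda^{q-d}b_{pq}^w,\qquad b_{pq}=\frac{r^p}{p!\,q!}\partial_{x_1}^p\partial_{\xi_1}^qb(0,0,\cdot),
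\]
where $N_1\eps/2\geq2K+1$. All the derivatives of the symbol of the difference are $O_K(h^{2K-1}(1+|t|+|\tau|)^{N_1})$. Hence the difference is $O_K(h^{2K-1})$ as an operator on the Schwartz space $\mathcal S(\bR;\cK)$, while each of the two operators is $O_K(h^{-2})$ on that space. Replacing all the $k$ factors therefore changes the function in \eqref{word} by $O_K(h)\|v\|$ in $\mathcal S(\bR;\cK)$.

\smallskip
{\it The coefficients.} Call $(p,q)$ {\it principal} if either $q<d$ and $p<N$, or $q=d$ and $p=0$. If $(p,q)$ is not principal, then $\lambda^{q-d}r^p\leq h^{\eps/2}$. In that case $\lambda^{q-d}b_{pq}$ is $O_K(h^{\eps/2})$ times an element of $\cF'$ bounded by $1$, which has degree $0$.

For the principal terms, consider $F(t,s)=m_0^{-d}[b(rt,m_0s,\cdot)]_{B'}$ on $[0,2]^2$. We have $|\partial_t^p\partial_s^qF|\leq Cr^pm_0^{q-d}\leq C$ when $p+q=N+2$, since then $q\geq2$ or $p>N$. By \eqref{deg}, the means of $F$ on the translates of $[0,1]\times[0,\lambda/m_0]$ in this square are bounded. Lemma \ref{lem means} gives $|[b_{pq}]_{B'}|\leq Cm_0^{d-q}$ for principal $(p,q)$. Thus $b_{pq}/C$ belongs to $\cF'$ and has degree $d-q$ with respect to $(W_0,L\lambda)$.

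Now expand the product. By the inductive hypothesis \eqref{B}, the terms with a nonprincipal factor contribute $O_K(h^{\eps/2})\|v\|$ in $\mathcal S(\bR;\cK)$. There are at most $(3N)^k$ other terms. For each of them set $\bar p=\sum p_i$ and $\bar q=\sum q_i$, and notice that $\bar p\leq N(D-\bar q)$. Such a term is the product of a scalar function of $t$ and a vector in $\cK$ of norm at most
\begin{equation}\label{vec}
C^{k+1}k^{\gamma'(D-\bar q)}\|v\| .
\end{equation}

\smallskip
{\it The scalar factor.} This is an average of functions $\Pi\theta$, where $\Pi$ is a product of $\bar p$ factors $t$ and $\bar q$ factors $D_t$, in some order. The function $\theta$ is entire, and
\[
|\theta(t+w)|\leq C\exp\big(-\tfrac12t^{2M}+C|w|^{2M}\big),\qquad t\in\bR,\ w\in\mathbb C.
\]
Let $\ell=k^{1/(2M)}$. Cauchy's inequality on $\bar q$ nested discs, centered at $t$ and of radius at most $\ell$, gives
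\[
|\Pi\theta(t)|\leq C^{k+1}(\bar q/\ell)^{\bar q}(\ell+|t|)^{\bar p}e^{-t^{2M}/2}.
\]
We have $\bar q\leq2k$ and $(1+|t|/\ell)^{\bar p}\leq e^{2Nk|t|/\ell}\leq C^ke^{t^{2M}/4}$. Therefore
\[
|\Pi\theta(t)|\leq C^{k+1}k^{\gamma\bar q+\bar p/(2M)}e^{-t^{2M}/4}.
\]
After multiplication by \eqref{vec}, the exponent of $k$ is at most $\gamma D$, by \eqref{gamma}. This proves \eqref{word} for $h$ small.

\subsection{The lower bound}\label{sec pos}
We apply Lemma \ref{lem bern} to $A=(\omega+V)^w+2E_0$ and to the operators $(h^p\partial_{x_1}^pV)^w$, with $q=1+p/2$. If $\lambda=\sqrt E\leq h^{1/10}$, we take as $S_E$ the operator just constructed. For larger $\lambda$ we use Lemma \ref{lem easy} with $a=\omega+V$. This is possible because $|(h/\lambda)^p\partial_{x_1}^pV|\leq\lambda^2$ on $\{|a|\leq\lambda^2\}$, for $0\leq p<N$. We obtain the Bernstein inequalities
\begin{equation}\label{bernV}
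\|(h^p\partial_{x_1}^pV)^wP_E\|\leq CE^{1+p/2},\qquad E\geq E_0,\ 0\leq p<N,
\end{equation}
where $C$ does not depend on $\delta$.

We use them to replace $V$ by its averages at a smaller scale. Let $\beta\in(0,1)$ and require $\delta\leq\beta^2$. We claim that, for $h$ small,
\begin{equation}\label{low}
P_EV^wP_E\geq-C\beta E,\qquad E\geq E_0,
\end{equation}
with $C$ independent of $\beta$. If $\lambda=\sqrt E\geq h^{1/10}$, this follows from $V\geq-h^{1/3}$ and \eqref{FP}. Otherwise let $r=h/\lambda$ and
\[
\widetilde V(x_1,y)=\int_0^1V(x_1+\beta rs,y)\,ds=V+\sum_{p=1}^{N-1}\frac{(\beta r)^p}{(p+1)!}\partial_{x_1}^pV+O(h^3),
\]
the remainder being estimated in $C_b^\infty$. By \eqref{bernV}, $\|(\widetilde V-V)^wP_E\|\leq(C\beta+o(1))E$. On the other hand, \eqref{hyp} with $|I|=\beta r$ and $|J|=\beta\lambda$ shows that $\widetilde V(x_1,\cdot)+\beta^2E\in\cF'$ is nonnegative in mean, for every $x_1$. By \eqref{P} in dimension $n-1$,
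\[
\widetilde V^w\geq-\beta^2E-h^{2-\eps/2}\geq-(\beta^2+h^{\eps/2})E .
\]
This proves \eqref{low}.

We now combine the different energy scales, as in the localization of large matrices in \cite{LS}. Let $\Delta_i$ be the spectral projection of $A$ on $[2^iE_0,2^{i+1}E_0)$, and let $H=A^{-1/2}V^wA^{-1/2}$. By \eqref{bernV} with $p=0$, we have $\|\Delta_iH\Delta_j\|\leq C2^{-|i-j|/2}$. For an integer $m\geq1$ set
\[
H_m=\sum_{i,j}\Big(1-\frac{|i-j|}m\Big)_+\Delta_iH\Delta_j .
\]
Schur's test gives $\|H-H_m\|\leq C/m$. Moreover, $H_m$ is the average of the block diagonal parts of $H$ over the $m$ partitions of $\mathbb Z$ into blocks of $m$ consecutive integers. Each block is bounded below by $-C\beta2^m$, by \eqref{low}. Hence
\[
H\geq-C/m-C\beta2^m\geq-\tfrac12,
\]
if we choose first $m$ large and then $\beta$ small. This fixes $\delta$.

We have shown that $V^w\geq-A/2$, and so $V^w+T=\frac12(V^w+A)\geq E_0/4$. If we had $E_0>h^{2-\eps}$, the definition of $E_0$ would give $\inf\sigma(V^w+T)=0$. Therefore $E_0=h^{2-\eps}$, and $(\omega+V)^w\geq-h^{2-\eps}$. Finally, for $\lambda\geq h^{1-\eps}$ we have $E_0/\lambda^2\leq h^\eps$, so that \eqref{JA} implies \eqref{J}. Proposition \ref{pro model} is proved.\qed

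\section{General symbols}\label{sec cz}
We complete the proof of Proposition \ref{pro ind} in dimension $n$. Testing on Euclidean cubes of side $h^{1/2}$ shows that, for $h$ small, $\lambda\geq h^{1/10}$ and $b\in\cF$ of degree $d$,
\begin{equation}\label{pointwise}
a\geq-Ch^{1/2},\qquad|b|\leq4\lambda^d\ \text{ on }\{|a|\leq\lambda^2\}.
\end{equation}
So in this range we can use Lemma \ref{lem easy}. From now on $h^{1-\eps}\leq\lambda\leq h^{1/10}$.

\subsection{The Calder\'on--Zygmund decomposition}
Let $M_0\geq1$ bound the derivatives of order at most $4$ of the elements of $\cF$. Set
\[
\rho(z)=\max\Big\{\lambda^{1/2},\ \max_{0\leq j\leq3}\big(|\nabla^ja(z)|/M_0\big)^{1/(4-j)}\Big\}\leq1,\qquad g_z=\frac{|dz|^2}{\rho(z)^2}.
\]
By Taylor's formula there is $c>0$ such that $\frac12\leq\rho(z')/\rho(z)\leq2$ when $|z-z'|\leq c\rho(z)$. For the other pairs of points $\rho(z)/\rho(z')\leq\rho(z')|z-z'|/(ch)$, because $\rho^2\geq h$. Thus $g$ is uniformly slowly varying and temperate for the $h$-calculus. Its Planck function is $h/\rho^2\leq h^\eps$, and $a\in S(\rho^4,g)$ uniformly.

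Let $\varrho>0$ be small; it will be fixed below in terms of $\cF$ only. There are points $z_\nu$ and functions $\chi_\nu,\psi_\nu$ with values in $[0,1]$, bounded in $S(1,g)$, with the following properties (cf.\ \cite[Lemma 18.4.4]{H}). They are supported in the balls $B(z_\nu,\varrho\rho_\nu)$, $\rho_\nu=\rho(z_\nu)$, which have bounded overlap. Moreover $\sum\chi_\nu^2=1$, and $\psi_\nu=1$ near the support of $\chi_\nu$.

We rescale each ball by setting
\begin{gather*}
h_\nu=h/\rho_\nu^2,\qquad\lambda_\nu=\lambda/\rho_\nu^2,\\
a_\nu(z)=\rho_\nu^{-4}a(z_\nu+\rho_\nu z),\qquad b_\nu(z)=\rho_\nu^{-2d}b(z_\nu+\rho_\nu z),
\end{gather*}
for $b\in\cF$ of degree $d$. A unitary map turns the $h$-quantization in the old variables into the $h_\nu$-quantization in the new ones. We leave it implicit, and keep the notation $\chi_\nu,\psi_\nu$ for the rescaled cutoffs. We have $h_\nu\leq h^\eps$ and $h_\nu^{1-\eps}\leq\lambda_\nu\leq1$.

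The $a_\nu$ are bounded in $C^\infty$ on every fixed ball. The same is true of the $b_\nu$, by Lemma \ref{lem means}: their derivatives of order at least $4$ are bounded, and so are, locally, their means on cubes of side $h_\nu^{1/2}$. These bounds do not depend on $\delta$ or $K$. Fix $\psi\in C_c^\infty(B(0,2))$, with values in $[0,1]$ and equal to $1$ on $B(0,1)$.

\subsection{The local estimates}
\begin{lemma}\label{lem local}
There exist $\varrho,\delta,\gamma<1$ and $C$ such that the following holds for every $K$ and $h$ small. For each $\nu$ there are a symbol $\underline a_\nu$, in a fixed bounded subset of $C_b^\infty$, and an operator $S_\nu$, such that $\underline a_\nu\leq a_\nu$ on $B(0,\varrho)$ and
\begin{equation}\label{Jloc}
\|v-S_\nu v\|^2\leq C\lambda_\nu^{-2}\langle\underline a_\nu^wv,v\rangle+\tfrac14\eta\|v\|^2 .
\end{equation}
Moreover, for $k\leq K$ and $b_i\in\cF$ of degree $d_i$ with respect to $(a,\lambda)$,
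\begin{equation}\label{Bloc}
\|(\psi b_{1,\nu})^w\cdots(\psi b_{k,\nu})^w\chi_\nu^wS_\nu\|\leq C^{k+1}(k^\gamma\lambda_\nu)^{d_1+\dots+d_k}.
\end{equation}
The constant in \eqref{Jloc} can be replaced by any larger one, provided $h$ is small enough.
\end{lemma}
\begin{proof}
In each of the cases below we obtain \eqref{Jloc} with $\eta/8+o(1)$ in place of $\eta/4$, together with $\underline a_\nu^w\geq-o(\lambda_\nu^2)$. This allows us to increase the constant, and in particular to use the same one in all cases.

If $\lambda_\nu\geq h_\nu^{1/10}$, we take $\underline a_\nu=\psi(\cdot/2)a_\nu$ and use Lemma \ref{lem easy}, arguing as for \eqref{pointwise}.

Otherwise $\rho_\nu>\lambda^{1/2}$. Then $a_\nu$ belongs to the compact set $\cG\subset C^\infty(\bR^{2n})$ of the functions $f$ such that
\[
\max_{j\leq3}|\nabla^jf(0)|=M_0,\qquad\|\nabla^jf\|_\infty\leq\sup_{b\in\cF}\|\nabla^jb\|_\infty\quad(j\geq4).
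\]
Let $\cG_+$ be the compact subset of the nonnegative functions. Every limit of such $a_\nu$ as $h\to0$ lies in $\cG_+$, because the means of $a_\nu$ on cubes of side $h_\nu^{1/2}$ are nonnegative. By compactness it is enough to treat the $a_\nu$ in a small neighborhood, in $\cG$, of a given $f\in\cG_+$.

If $f(0)>0$, we take for $\underline a_\nu$ the constant $f(0)/2$, and $S_\nu=0$.

Suppose that $f(0)=0$. Then $\nabla f(0)=0$. Also $\nabla^2f(0)\neq0$, since otherwise the cubic term would be nonzero and $f$ would change sign. After a linear symplectic change of variables, $\partial_{\xi_1}^2f(0)=3$. On a fixed neighborhood of $0$ we then have $2\leq\partial_{\xi_1}^2a_\nu\leq4$, and the equation $\partial_{\xi_1}a_\nu=0$ defines a function $\xi_1=\alpha(x_1,y)$ with uniform $C^\infty$ bounds. We cut off $\alpha$ outside a smaller neighborhood.

Along the flow of $q_s=-x_1\alpha(sx_1,y)$, the quantities $x_1$ and $\xi_1-s\alpha(sx_1,y)$ are constant, and the motion of $y$ does not depend on $\xi_1$. We cut off $q_s$ for large $(x_1,\xi_1)$, which does not affect the trajectories starting near $0$. The time-one flow, composed with the above linear map, is a map $\kappa$ as in \eqref{egorov}. For some fixed $r_0\in(0,1)$ we have $\kappa(B(0,5r_0))\subset B(0,1)$ and
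\begin{equation}\label{normal}
\xi_1^2+W\leq a_\nu\circ\kappa\leq2\xi_1^2+W\quad\text{on }B(0,5r_0),\qquad W(x_1,y):=a_\nu\circ\kappa(x_1,0,y).
\end{equation}
Since $\kappa(0)\to0$ as $a_\nu\to f$, we can also arrange that $\kappa(B(0,r_0))\supset B(0,\varrho)$. The number $\varrho$, and with it the bounds for the cutoffs, is now fixed.

Let $M_1\geq1$ bound $W$ on $\{|(x_1,y)|\leq5r_0\}$. Let $\zeta(x_1,y)$ be a cutoff with values in $[0,1]$, equal to $1$ for $|(x_1,y)|\leq r_0$ and to $0$ for $|(x_1,y)|\geq2r_0$. Set
\[
V=\zeta W+(1-\zeta)M_1,\qquad\underline a_\nu=(\omega+V)\circ\kappa^{-1}.
\]
Then $\underline a_\nu\leq a_\nu$ on $B(0,\varrho)$, and $V\geq-Ch_\nu^{1/2}\geq-h_\nu^{1/3}$. Furthermore,
\begin{equation}\label{two}
2\xi_1^2+V\geq a_\nu\circ\kappa\ \text{ on }B(0,4r_0),\qquad2\xi_1^2+V\geq r_0^2\ \text{ outside }B(0,3r_0).
\end{equation}
By \eqref{egorov}, $V$ and the symbols of $U^*(\psi b_\nu)^wU$ and $U^*\chi_\nu^wU$ lie in a bounded set, which we take convex and containing $0$, and which depends only on $\cF$. Apply Proposition \ref{pro model} to this set, with $\eps$ and $\eta/8$. Let $\delta_1$ be the resulting box parameter, and require $\delta\leq\eps\delta_1/2$.

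Let $B_0=\Phi_0(Q)$ be a $(\delta_1,K+1)$-box for the Planck constant $h_\nu$. The derivatives of order $l\leq K$, $l\geq1$, of $z_\nu+\rho_\nu\kappa\circ\Phi_0$ are $O_K(h^{\eps\delta_1l})$. So this map defines a $(\delta,K)$-box for the Planck constant $h$. Since $B_0$ has small diameter, it is either contained in $B(0,4r_0)$ or disjoint from $B(0,3r_0)$. We use the hypotheses on $a$ and $b$ in the first case, and the boundedness of $\psi b_\nu$ in the second. In both cases \eqref{two} gives
\[
[2\xi_1^2+V]_{B_0}\geq0,\qquad|[(\psi b_\nu)\circ\kappa]_{B_0}|\leq C\big([2\xi_1^2+V]_{B_0}+\lambda_\nu^2\big)^{d/2}.
\]
The remainder in \eqref{egorov} satisfies the latter bound too, because $h_\nu^2\leq\lambda_\nu^2\leq\lambda_\nu^d$.

Hence Proposition \ref{pro model} provides an operator $S$, and we set $S_\nu=USU^*$. Estimate \eqref{Bloc} follows from \eqref{B} with $k+1$ factors, the last of degree $0$. Estimate \eqref{Jloc} and the lower bound for $\underline a_\nu^w$ follow from
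\[
U(\omega+V)^wU^*=\underline a_\nu^w+O(h_\nu^2),\qquad h_\nu^{2-\eps}=o(\lambda_\nu^2).\qedhere
\]
\end{proof}

\subsection{Conclusion of the proof of Proposition \ref{pro ind}}
We return to the original variables. Let $X=(\chi_\nu^w)_\nu$ and $Y=(\psi_\nu^w)_\nu$, regarded as operators $L^2\to\ell^2(L^2)$. Their symbols are bounded in $S(1,g)$, with values in $\ell^2$. The Weyl calculus gives $\|Y\|\leq C$, $X^*X=1+o(1)$ and
\begin{gather}
X^*\diag\big((\psi_\nu a)^w\big)X=a^w+O(h^2),\qquad\diag(1-\psi_\nu^w)X=O(h^\infty),\label{ims}\\
b_1^w\cdots b_k^wX^*=Y^*\diag\big((\psi_\nu b_1)^w\cdots(\psi_\nu b_k)^w\chi_\nu^w\big)+O(h^\infty).\label{prod}
\end{gather}
Indeed, in the first formula the leading term is $\sum\chi_\nu^2a=a$, the first order terms cancel, and the remainder lies in $S(\rho^4(h/\rho^2)^2,g)=S(h^2,g)$. In the other two formulas the asymptotic expansions of the two sides agree to all orders, and $h/\rho^2\leq h^\eps$.

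Define $S=X^*\diag(S_\nu)X$. After rescaling, the $\nu$-th diagonal entry in \eqref{prod} equals
\[
\rho_\nu^{2(d_1+\dots+d_k)}(\psi b_{1,\nu})^w\cdots(\psi b_{k,\nu})^w\chi_\nu^w+O(h^\infty),
\]
since $\psi=\psi_\nu=1$ near the support of $\chi_\nu$. As $\rho_\nu^2\lambda_\nu=\lambda\geq h$, estimate \eqref{B} follows from \eqref{Bloc}.

It remains to prove \eqref{J}. We have $\underline a_\nu\leq\psi_\nu a_\nu+C(1-\psi_\nu)$ everywhere. Hence \eqref{FP}, with Planck constant $h_\nu$, gives
\[
\rho_\nu^4\,\underline a_\nu^w\leq(\psi_\nu a)^w+C\rho_\nu^4(1-\psi_\nu^w)+Ch^2 .
\]
Combining this inequality with \eqref{Jloc} and \eqref{ims}, we obtain
\begin{align*}
\|u-Su\|^2&\leq2\sum_\nu\|(1-S_\nu)\chi_\nu^wu\|^2+o(1)\|u\|^2\\
&\leq2C\lambda^{-2}\sum_\nu\rho_\nu^4\langle\underline a_\nu^w\chi_\nu^wu,\chi_\nu^wu\rangle+\big(\tfrac12\eta+o(1)\big)\|u\|^2\\
&\leq2C\lambda^{-2}\langle a^wu,u\rangle+\big(\tfrac12\eta+o(1)\big)\|u\|^2,
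\end{align*}
because $h^2/\lambda^2\leq h^{2\eps}$. Here, as in the range $\lambda\geq h^{1/10}$, the constant can be taken as large as we wish. So a single constant serves in both \eqref{J} and \eqref{B}. This completes the induction, and with it the proofs of Theorem \ref{main} and Corollary \ref{cor gromov}.\qed

\begin{thebibliography}{99}
\bibitem{D} W. Deng, {\it Structure constants of the Weyl calculus}, arXiv:1109.4793.
\bibitem{F} C. Fefferman, {\it The uncertainty principle}, Bull. Amer. Math. Soc. (N.S.) 9 (1983), 129--206.
\bibitem{FP78} C. Fefferman and D. H. Phong, {\it On positivity of pseudo-differential operators}, Proc. Nat. Acad. Sci. U.S.A. 75 (1978), 4673--4674.
\bibitem{FP81} C. Fefferman and D. H. Phong, {\it The uncertainty principle and sharp G\aa rding inequalities}, Comm. Pure Appl. Math. 34 (1981), 285--331.
\bibitem{FP82} C. Fefferman and D. H. Phong, {\it Symplectic geometry and positivity of pseudo-differential operators}, Proc. Nat. Acad. Sci. U.S.A. 79 (1982), 710--713.
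\bibitem{G} M. Gromov, {\it Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985), 307--347.
\bibitem{He} F. H\'erau, {\it Fefferman's SAK principle in one dimension}, Ann. Inst. Fourier 50 (2000), 1229--1264.
\bibitem{H77} L. H\"ormander, {\it The Cauchy problem for differential equations with double characteristics}, J. Analyse Math. 32 (1977), 118--196.
\bibitem{H} L. H\"ormander, {\it The Analysis of Linear Partial Differential Operators III}, Springer, 1985.
\bibitem{Ko} P. Koosis, {\it The Logarithmic Integral I}, Cambridge University Press, 1988.
\bibitem{LN} N. Lerner and J. Nourrigat, {\it Lower bounds for pseudo-differential operators}, Ann. Inst. Fourier 40 (1990), 657--682.
\bibitem{LS} E. H. Lieb and J. P. Solovej, {\it Ground state energy of the one-component charged Bose gas}, Comm. Math. Phys. 217 (2001), 127--163.
\bibitem{MM1} L. Maniccia and M. Mughetti, {\it SAK principle for a class of Grushin-type operators}, Rev. Mat. Iberoam. 22 (2006), 259--286.
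\bibitem{MM2} L. Maniccia and M. Mughetti, {\it A priori estimates for second order operators with symplectic characteristic manifold}, Trans. Amer. Math. Soc. 359 (2007), 5193--5206.
\bibitem{MMc} D. Masson and W. K. McClary, {\it Classes of $C^\infty$ vectors and essential self-adjointness}, J. Funct. Anal. 10 (1972), 19--32.
\bibitem{Me} A. Melin, {\it Lower bounds for pseudo-differential operators}, Ark. Mat. 9 (1971), 117--140.
\bibitem{Mu} S. Mustapha, {\it Principe d'incertitude SAK de Fefferman}, C. R. Math. Acad. Sci. Paris 342 (2006), 11--15.
\bibitem{N} F. Nicola, {\it The Fefferman-Phong uncertainty principle for representations of Lie groups and applications}, arXiv preprint, 2024.
\bibitem{Nu} A. E. Nussbaum, {\it Quasi-analytic vectors}, Ark. Mat. 6 (1965), 179--191.
\bibitem{Z} M. Zworski, {\it Semiclassical Analysis}, American Mathematical Society, 2012.
\end{thebibliography}

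\end{document}
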